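\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\W}{\wedge}
\newcommand{\f}{\varphi}
\newcommand{\psip}{\psi_{\scriptscriptstyle +}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\G}{{\rm G}}
\newcommand{\Su}{{\mathbb S}^1}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
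\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ddb}{i\partial\bar\partial}

\numberwithin{equation}{section}

\title[Closed warped G$_2$-structures and symplectic half-flat manifolds]
{Closed warped G$_{\mathbf2}$-structures and symplectic half-flat manifolds with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C10, 53C25, 53D05}
\keywords{$\G_2$-structure, $\SU(3)$-structure, symplectic half-flat, warped product, crepant resolution}

\begin{document}

\begin{abstract}
We prove that every finitely presented group is the fundamental group of a compact symplectic half-flat 6-manifold,
and that there are infinitely many simply connected ones with vanishing third Betti number.
This rests on two general existence results.
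The first is an analogue of the Calabi--Yau theorem which needs no integrability:
the warping function of a closed warped $\G_2$-structure on a compact manifold $M^6\times\Su$ can be replaced by any larger function,
keeping the symplectic form on $M^6$ and the cohomology class fixed.
In particular, $M^6\times\Su$ has a closed warped $\G_2$-structure if and only if $M^6$ is symplectic half-flat.
The second states that every compact symplectic half-flat orbifold has a symplectic half-flat crepant resolution.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M^6,\omega)$ be a compact K\"ahler threefold with a nowhere vanishing holomorphic 3-form $\Psi$.
By Yau's theorem \cite{Yau}, the class of $\omega$ contains a K\"ahler form for which the norm of $\Psi$ is constant.
Using Moser's lemma, one can equally keep $\omega$ fixed and move $\Psi$ in its cohomology class.
The construction of Calabi--Yau structures is thus reduced to an open condition on closed forms.
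This is why operations such as the crepant resolution of orbifolds produce so many of them.

An $\SU(3)$-structure $(\omega,\psip)$ on a 6-manifold is {\em symplectic half-flat} when $\omega$ and the real part $\psip$ of the complex volume form are closed,
with no assumption on the imaginary part.
Equivalently, $\omega\W ds+\psip$ is a closed $\G_2$-structure on $M^6\times\Su$, whose metric is then a Riemannian product.
More generally, Fino and Raffero \cite{FiRa} considered closed {\em warped} $\G_2$-structures, for which the length of the circle is a function $f$ on $M^6$,
as initial data for Bryant's Laplacian flow \cite{Bry}.
These correspond to pairs $(\omega,\rho)$ formed by a symplectic form and a compatible closed stable 3-form, whose norm is proportional to $f^{-3/2}$.
The same pairs are called {\em Type IIA structures} in the work of Fei, Phong, Picard and Zhang \cite{FPPZ}.

Compact examples are scarce. Besides Calabi--Yau manifolds, the known symplectic half-flat ones include tori \cite{TomVez}, nilmanifolds and solvmanifolds \cite{ConTom,DeBTom,FMOU},
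and twistor spaces of real and complex hyperbolic 4-manifolds \cite{PoRa,Xu}.
As far as we know, no simply connected example had been found on a manifold without Calabi--Yau structures.
On the other hand, Fine and Panov \cite{FiPa1,FiPa2} showed that the underlying symplectic condition $c_1=0$ imposes no restriction on the fundamental group.
Their manifolds are resolutions of twistor spaces of hyperbolic orbifolds, and the group is controlled by a theorem of Panov and Petrunin \cite{PaPe}.

Two questions arise. Does a non-constant warping function allow more manifolds than a constant one?
And does the closed 3-form force the topology to resemble that of the known examples?
In this paper we show that the answer to both is negative.

Section \ref{prelsect} collects the facts about stable forms that we need.
In Section \ref{warpsect}, we prove that the norm of $\rho$ can be changed into any smaller positive function, without changing $\omega$ or the class of $\rho$ (Theorem \ref{thmnorm}).
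Hence, every compact manifold with a Type IIA structure is symplectic half-flat (Corollary \ref{corwarp}).
Approximate solutions come from spirals in the style of Nash \cite{Nas}; convex integration was applied to open conditions on closed stable forms in \cite{Don,May}.
Since our condition is an equation and we want smooth solutions, a further step is needed.
We add a last oscillation of small amplitude, chosen so that the remaining problem becomes a scalar elliptic equation obeying the maximum principle.
In Section \ref{ressect}, we show that Type IIA structures on compact orbifolds pass to crepant resolutions, whatever the isotropy groups are (Theorem \ref{thmres}).
In Section \ref{exsect}, we apply both results to the orbifolds used by Fine and Panov.
We obtain compact symplectic half-flat manifolds with exact $\psip$ and any given finitely presented fundamental group,
as well as simply connected ones with $b_3=0$ and arbitrarily large $b_2$ (Theorem \ref{thmgroups}).

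\section{Preliminaries on SU(3)-structures and closed warped G$_2$-structures}\label{prelsect}
\subsection{Positive 3-forms}
Let $(V,\omega)$ be a six-dimensional symplectic vector space, oriented by $\omega^3$. A 3-form $\rho$ is {\em primitive} if $\omega\W\rho=0$.
It is {\em positive} if there are linear coordinates $z^j=x^j+iy^j$ and a number $\nu>0$ such that
\begin{equation}\label{normalform}
\omega=\sum_{j=1}^3dx^j\W dy^j,\qquad \rho=\sqrt{\nu}\,\re(dz^1\W dz^2\W dz^3).
\end{equation}
By \cite{Hit}, such a form determines the complex structure $J$.
Hence, it determines the metric $\omega(\cdot,J\cdot)$ and the form $\hat\rho\coloneqq-\rho(J\cdot,\cdot,\cdot)=*\rho$, and $\rho+i\hat\rho$ is of type $(3,0)$.
The positive forms are an open subset $\cP$ of the space of primitive forms, and $\nu=\nu(\rho)$ is the smooth function on $\cP$ given by
\[
\rho\W\hat\rho=\tfrac23\,\nu(\rho)\,\omega^3,\qquad\mbox{that is,}\qquad |\rho|_\rho^2=4\,\nu(\rho).
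\]
Here, the subscript refers to the metric induced by $\rho$.
The variation of $\rho\W\hat\rho$ in the direction $\gamma$ is $2\,\gamma\W\hat\rho$ (see \cite{Hit}). Thus, the differential of $\log\nu$ at $\rho$ is
\begin{equation}\label{ell}
\ell_\rho(\gamma)=2\,\frac{\langle\rho,\gamma\rangle_\rho}{|\rho|^2_\rho}.
\end{equation}

The map $L\coloneqq\omega\W\cdot:\Lambda^2V^*\to\Lambda^4V^*$ is an isomorphism. For $\xi\in V^*$ and $\chi\in\Lambda^3V^*$, we let
\[
\sigma_\xi\chi\coloneqq\xi\W L^{-1}(\xi\W\chi),
\]
which is a primitive 3-form. For $\rho\in\cP$ and $\xi\neq0$, we also consider the three-dimensional space
\[
E(\rho,\xi)\coloneqq\left\{\xi\W\beta \ |\ \beta\mbox{ is real of type }(1,1),\ \beta\W\omega^2=0,\ \iota_{\xi^\sharp}\beta=0\right\}.
\]

\begin{lemma}\label{lemalg}
Let $\rho\in\cP$ and $\xi\neq0$. Then
\begin{enumerate}[{\rm i)}]
\item\label{algi} $\ell_\rho(\sigma_\xi\hat\rho)=|\xi|^2_\rho$;
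\item\label{algii} every $\gamma\in E(\rho,\xi)$ equals $\sigma_\xi\gamma'$, for a 3-form $\gamma'$ depending linearly on $\gamma$ and smoothly on $(\rho,\xi)$;
\item\label{algiii} if $\gamma\in E(\rho,\xi)$ and $2|\gamma|^2_\rho<|\rho|^2_\rho$, then $\rho+\gamma\in\cP$ and
\[
\nu(\rho+\gamma)=\nu(\rho)\sqrt{1-2|\gamma|_\rho^2/|\rho|^2_\rho}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Define $X$ by $\iota_X\omega=\xi$, so that $JX=\xi^\sharp$. If $\chi$ is primitive, contracting $\omega\W\chi=0$ with $X$ gives $\sigma_\xi\chi=-\xi\W\iota_X\chi$.
In particular, $\sigma_\xi\hat\rho=\xi\W\iota_{\xi^\sharp}\rho$. Since $|\iota_{\xi^\sharp}\rho|^2=\frac12|\xi|^2|\rho|^2$, point \ref{algi}) follows from \eqref{ell}.
If $\gamma=\xi\W\beta$, the form $\gamma'\coloneqq-|X|^{-2}X^\flat\W\beta$ is primitive and satisfies \ref{algii}).

To prove \ref{algiii}), choose the coordinates \eqref{normalform} so that $\xi$ is a multiple of $dx^1$. Let $\Omega=dz^2\W dz^3$ and $\omega'=\omega-dx^1\W dy^1$.
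Then $\gamma=\sqrt\nu\,dx^1\W\beta$, where $\beta$ is an anti-self-dual form on $\C^2$. Put
\[
t\coloneqq\sqrt{1-|\beta|^2/2}=\sqrt{1-2|\gamma|^2/|\rho|^2},\qquad \Omega'\coloneqq t^{-1}(\re\Omega+\beta)+i\im\Omega.
\]
We have $\Omega'\W\Omega'=0$, $\Omega'\W\omega'=0$ and $\Omega'\W\overline{\Omega'}=\Omega\W\overline\Omega$.
Thus, $\Omega'$ defines a complex structure on $\R^4$ for which $\omega'$ is a definite $(1,1)$-form, and $\omega'$ is positive by continuity in $\beta$.
The assertion follows from the identity $\rho+\gamma=\sqrt\nu\,\re\left((t\,dx^1+i\,dy^1)\W\Omega'\right)$.
\end{proof}

\subsection{Closed warped G$_{\mathbf2}$-structures}
\begin{definition}
A {\em Type IIA structure} on a 6-manifold $M$ is a pair $(\omega,\rho)$, where $\omega$ is a symplectic form and $\rho$ is a closed 3-form which is positive at each point.
It is a {\em symplectic half-flat} $\SU(3)$-structure if $\nu(\rho)\equiv1$.
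\end{definition}

A warped $\G_2$-structure on $M\times\Su$ is a 3-form $\f=f\,\omega_1\W ds+\psip$, where $(\omega_1,\psip)$ is an $\SU(3)$-structure on $M$ and $f\in\mathcal{C}^\infty(M)$ is positive \cite{FiRa}.
It is closed exactly when $(\omega,\rho)\coloneqq(f\omega_1,\psip)$ is a Type IIA structure. Every Type IIA structure arises in this way, with
\begin{equation}\label{dictionary}
\f=\omega\W ds+\rho,\qquad \nu(\rho)=f^{-3}.
\end{equation}

We shall deform $\rho$ by means of the second order operator
\[
D:\Omega^3(M)\to\Omega^3(M),\qquad D\chi\coloneqq d\left(L^{-1}d\chi\right).
\]
On primitive forms it agrees, up to sign, with the operator $dd^\Lambda$ of \cite{TsYa}.
The form $D\chi$ is exact, and it is primitive because $\omega\W D\chi=dd\chi=0$.
For $\zeta\in\mathcal{C}^\infty(M)$ and $N\to\infty$, we have
\begin{equation}\label{symbol}
N^{-2}D\left(e^{iN\zeta}\chi\right)=-e^{iN\zeta}\,\sigma_{d\zeta}\chi+O(N^{-1}).
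\end{equation}

\begin{notation}
Manifolds and orbifolds are connected and without boundary, and orbifolds are effective.
We denote by $\cP(M)$ the total space of the bundle of positive forms on $(M,\omega)$.
\end{notation}

\section{Prescribing the warping function}\label{warpsect}
The mechanism behind the result of this section can be seen on the torus.
\begin{example}
Consider on $\T^6=\C^3/(2\pi\Z)^6$ the flat structure $(\omega,\rho_0)$ given by \eqref{normalform} with $\nu=1$.
Choose orthogonal forms $\gamma_1,\gamma_2\in E(\rho_0,dx^1)$ having the same norm as $\rho_0$. For $0\leq r<1$, the form
\[
\rho_r\coloneqq\rho_0+\frac{r}{\sqrt2}\left(\cos(x^1)\,\gamma_1+\sin(x^1)\,\gamma_2\right)
\]
is closed and cohomologous to $\rho_0$. By Lemma \ref{lemalg}, it is positive and $\nu(\rho_r)\equiv\sqrt{1-r^2}$.
\end{example}

\begin{theorem}\label{thmnorm}
Let $(\omega,\rho_0)$ be a Type IIA structure on a compact 6-manifold $M$, and let $u$ be a smooth function with $0<u<\nu(\rho_0)$.
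Then, there exists a smooth 3-form $\rho$, cohomologous to $\rho_0$, such that $(\omega,\rho)$ is a Type IIA structure and $\nu(\rho)=u$.
\end{theorem}

We first fix some data depending only on $M$. Let $g$ be an auxiliary Riemannian metric.
Cover $M$ by open balls $U_1,\ldots,U_k$, and choose functions $\eta_j\in\mathcal{C}_c^\infty(U_j)$ and $\zeta_j\in\mathcal{C}^\infty(M)$ such that $\sum\eta_j^2=1$ and
$\xi_j\coloneqq d\zeta_j$ has no zeros on $U_j$.
Multiplying $\zeta_2,\ldots,\zeta_k$ in turn by large constants, we can assume that $|\xi_j|_g>4\max_{i<j}\sup_M|\xi_i|_g$ on $\supp\eta_j$.
For $n\in\Z^k$, let
\[
|n|\coloneqq\sum_j|n_j|,\qquad n\cdot\xi\coloneqq\sum_jn_j\xi_j,\qquad A_n\coloneqq\bigcap_{n_j\neq0}\supp\eta_j,
\]
with $A_0=M$. Looking at the last non-zero entry of $n$, we see that
\begin{equation}\label{nonres}
n\cdot\xi\ \mbox{ has no zeros on the compact set }A_n,\qquad\mbox{whenever }0<|n|\leq4.
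\end{equation}

\subsection{Approximate solutions}
What matters in the next lemma is that the compact set is independent of the accuracy.
\begin{lemma}\label{lemapprox}
Let $\rho_0$ and $u$ be as in Theorem \ref{thmnorm}. There is a compact set $K\subset\cP(M)$ with the following property.
For every smooth function $v$ with $u\leq v<\nu(\rho_0)$ and every $\varepsilon>0$, there is a smooth form $\rho=\rho_0+D\chi$ with values in $K$ such that
$|\log\nu(\rho)-\log v|<\varepsilon$.
\end{lemma}
\begin{proof}
Let $a\coloneqq\min_M u/\nu(\rho_0)>0$, and let $K_0$ be the image of $\rho_0$. For $j=1,\ldots,k$, let $K_j$ be a compact neighbourhood in $\cP(M)$ of the set
\[
\left\{\rho+\gamma\ |\ \rho\in K_{j-1},\ \gamma\in E(\rho,\xi)\mbox{ for some }\xi\neq0,\ 2|\gamma|^2_\rho\leq(1-a^2)|\rho|^2_\rho\right\}.
\]
This set is compact, and it is contained in $\cP(M)$ by Lemma \ref{lemalg}. We put $K\coloneqq K_k$.

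Given $v$, there are smooth functions $r_j$ with compact support in $U_j$ such that
\[
1-r_j^2=\left(v/\nu(\rho_0)\right)^{2\eta_j^2}\geq a^2.
\]
Indeed, as $v<\nu(\rho_0)$ and $(1-e^{-t})/t$ is smooth and positive, we can take for $r_j$ the product of $\eta_j$ and a positive smooth function.

Suppose that $\rho_{j-1}$ has been constructed, with values in $K_{j-1}$.
The bundle $E(\rho_{j-1},\xi_j)$ is trivial over the ball $U_j$, so it has orthogonal sections $\gamma_1,\gamma_2$ with the same pointwise norm as $\rho_{j-1}$.
With $\gamma'_1,\gamma'_2$ as in point \ref{algii}) of Lemma \ref{lemalg}, let
\[
\rho_j\coloneqq\rho_{j-1}-N^{-2}D\left(\frac{r_j}{\sqrt2}\left(\cos(N\zeta_j)\,\gamma'_1+\sin(N\zeta_j)\,\gamma'_2\right)\right).
\]
By \eqref{symbol},
\[
\rho_j=\rho_{j-1}+\frac{r_j}{\sqrt2}\left(\cos(N\zeta_j)\,\gamma_1+\sin(N\zeta_j)\,\gamma_2\right)+O(N^{-1}).
\]
Hence, for $N$ large, $\rho_j$ has values in $K_j$ and, by point \ref{algiii}) of the same lemma,
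\[
\left|\log\nu(\rho_j)-\log\nu(\rho_{j-1})-\eta_j^2\log\left(v/\nu(\rho_0)\right)\right|<\varepsilon/k.
\]
Summing over $j$ shows that $\rho\coloneqq\rho_k$ has the required properties.
\end{proof}

\subsection{A small oscillation}
We have no control on the derivatives of the forms just constructed.
We therefore add a further oscillation, so fast that these derivatives become negligible. This time all the balls are treated at once.
As in K\"all\'en's work on isometric embeddings \cite{Kal}, the error is made small to higher order before the final correction.

By a {\em profile} we mean a real, finite sum $\chi(p,\theta)=\sum_n\chi_n(p)\,e^{in\cdot\theta}$, where $p\in M$, $\theta\in\T^k=(\R/2\pi\Z)^k$, and the $\chi_n$ are smooth complex 3-forms on $M$.
In view of \eqref{symbol}, we let
\[
D_0\chi\coloneqq-\sum_n\left(\sigma_{n\cdot\xi}\,\chi_n\right)e^{in\cdot\theta}.
\]
Notice that $D_0$ involves no derivatives along $M$.

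\begin{lemma}\label{lemprofile}
Let $K\subset\cP(M)$ be compact. There is $\delta_0>0$ such that every smooth 3-form $\rho$ with values in $K$ admits a smooth family of profiles
$\chi^\delta$, $|\delta|\leq\delta_0$, with $\chi^0=0$ and
\begin{equation}\label{profileeq}
\log\nu\left(\rho+D_0\chi^\delta\right)=\log\nu(\rho)-\delta^2+\delta^5R(\delta,p,\theta).
\end{equation}
The function $R$ is smooth. Moreover, $\chi^\delta$, $R$ and each of their derivatives with respect to $(\delta,\theta)$ are bounded by constants which depend on $K$ but not on $\rho$.
\end{lemma}
\begin{proof}
Say that a trigonometric polynomial in $\theta$, whose coefficients are functions or forms on $M$, has {\em class} $l$ if its $n$-th coefficient vanishes for $|n|>l$ and is supported in $A_n$.
Since $A_n\cap A_{n'}\subseteq A_{n+n'}$, classes add up under pointwise multilinear operations. They are preserved by $D_0$.

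Choose orthogonal sections $\gamma_{j1},\gamma_{j2}$ of $E(\rho,\xi_j)$ over $U_j$ with the same norm as $\rho$.
By point \ref{algii}) of Lemma \ref{lemalg}, there is a profile $\chi_{(1)}$ of class 1 with
\[
D_0\chi_{(1)}=\sum_j\eta_j\left(\cos\theta_j\,\gamma_{j1}+\sin\theta_j\,\gamma_{j2}\right).
\]
If $\gamma$ denotes the $j$-th summand, point \ref{algiii}) gives
\[
\log\nu(\rho+t\gamma)=\log\nu(\rho)+\tfrac12\log(1-2t^2\eta_j^2)=\log\nu(\rho)-t^2\eta_j^2+O(t^4).
\]
Therefore, the Taylor expansion in $t$ of $\log\nu(\rho+tD_0\chi_{(1)})$ has no linear term.
The mean over $\T^k$ of its quadratic coefficient is $-\sum\eta_j^2=-1$, because the terms involving two different summands have mean zero.

We define profiles $\chi_{(l)}$ of class $l$, for $l=2,3,4$, by induction. The coefficient of $t^l$ in
\[
\log\nu\Big(\rho+\sum_{m<l}t^mD_0\chi_{(m)}\Big)
\]
is a trigonometric polynomial $\sum_ne_n\,e^{in\cdot\theta}$ of class $l$. Let
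\[
\chi_{(l)}\coloneqq\sum_{n\neq0}\frac{e_n}{|n\cdot\xi|_\rho^2}\,e^{in\cdot\theta}\,\hat\rho,
\]
which is smooth by \eqref{nonres}. By point \ref{algi}) of Lemma \ref{lemalg}, $\ell_\rho(D_0\chi_{(l)})=-\sum_{n\neq0}e_n\,e^{in\cdot\theta}$.
Adding $t^lD_0\chi_{(l)}$ thus replaces the coefficient of $t^l$ by its mean, and it leaves the previous coefficients unchanged. We end up with
\[
\log\nu\Big(\rho+\sum_{l=1}^4t^lD_0\chi_{(l)}\Big)=\log\nu(\rho)-t^2+c_3t^3+c_4t^4+O(t^5),
\]
for some $c_3,c_4\in\mathcal{C}^\infty(M)$. Now let $\chi^\delta\coloneqq\sum_{l=1}^4t^l\chi_{(l)}$, where
\[
t=\delta+a_2\delta^2+a_3\delta^3,\qquad a_2\coloneqq\tfrac12c_3,\qquad a_3\coloneqq\tfrac12\left(c_4+3c_3a_2-a_2^2\right).
\]
The terms in $\delta^3$ and $\delta^4$ cancel, and we obtain \eqref{profileeq}.

The construction at a point $p$ only uses the values at $p$ of $\rho$, $\eta_j$, $\xi_j$, $\gamma_{j1}$ and $\gamma_{j2}$.
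These are bounded in terms of $K$, and the denominators $|n\cdot\xi|_\rho$ are bounded from below on $A_n$ in terms of $K$.
This gives a uniform $\delta_0$ and the bounds on $\chi^\delta$. Those on $R$ follow from Taylor's formula.
\end{proof}

\subsection{Exact solutions}
\begin{proposition}\label{propexact}
Let $K\subset\cP(M)$ be compact. For every sufficiently small $\delta>0$, the following holds.
If $\rho$ is a smooth 3-form with values in $K$ and $u$ is a positive smooth function with
\begin{equation}\label{almost}
\left|\log\nu(\rho)-\delta^2-\log u\right|\leq\delta^5,
\end{equation}
then there is a smooth 3-form $\chi$ such that $\rho+D\chi$ is positive and $\nu(\rho+D\chi)=u$.
\end{proposition}
\begin{proof}
In this proof, $C$ denotes constants independent of $\rho$, $u$, $\delta$ and of a parameter $N\geq1$.
The latter is chosen last, and it is large depending on $\rho$, $u$ and $\delta$. We use the scaled H\"older norms
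\[
\|\alpha\|_l\coloneqq\sum_{m=0}^lN^{-m}\sup_M|\nabla^m\alpha|_g+N^{-l-\frac12}\,[\nabla^l\alpha]_{\frac12}.
\]
The operator $D_N\coloneqq N^{-2}D$ satisfies $\|D_N\alpha\|_0\leq C\|\alpha\|_2$.
If $F(p,\theta)$ is a smooth family of functions or forms, we write $\langle F\rangle(p)\coloneqq F(p,N\zeta_1(p),\ldots,N\zeta_k(p))$.
Derivatives of $F$ with respect to $p$ enter the scaled norms with a negative power of $N$. Hence,
\begin{equation}\label{twoscale}
\limsup_{N\to\infty}\|\langle F\rangle\|_l\leq C\sup_{p\in M}\|F(p,\cdot)\|_{\mathcal{C}^{l+1}(\T^k)},\qquad
\lim_{N\to\infty}\left\|D_N\langle\chi\rangle-\langle D_0\chi\rangle\right\|_0=0,
\end{equation}
the second statement holding for every profile $\chi$.

Let $\chi^\delta$ be given by Lemma \ref{lemprofile}, and put
\[
\rho_1\coloneqq\rho+D_N\langle\chi^\delta\rangle,\qquad \chi_*\coloneqq\hat\rho+\delta\,\langle\partial_\delta\chi^\delta\rangle.
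\]
For $N$ large, we have $\|\rho\|_0\leq C$, $\|\rho_1-\rho\|_0\leq C\delta$, $\|\chi_*\|_2\leq C$ and $\|\chi_*-\hat\rho\|_0\leq C\delta$.
In particular, for $\delta$ small, $\rho_1$ has values in a fixed compact subset of $\cP(M)$. We look for a function $h$ solving
\[
\mathcal{F}(h)\coloneqq\log\nu\left(\rho_1+D_N(h\chi_*)\right)-\log u=0.
\]
By \eqref{profileeq}, \eqref{almost} and \eqref{twoscale},
\begin{equation}\label{est0}
\|\mathcal{F}(0)\|_0\leq C\delta^5.
\end{equation}

The linearization of $\mathcal{F}$ at $0$ has the form
\[
\cL h=\ell_{\rho_1}\left(D_N(h\chi_*)\right)=N^{-2}a^{ij}\nabla_i\nabla_jh+N^{-1}b^i\nabla_ih+c\,h,
\]
where $\|a\|_0+\|b\|_0+\|c\|_0\leq C$. By point \ref{algi}) of Lemma \ref{lemalg},
\[
a(\xi,\xi)=\ell_{\rho_1}(\sigma_\xi\chi_*)\geq(1-C\delta)\,|\xi|^2_\rho
\]
for every covector $\xi$, so $\cL$ is uniformly elliptic.
The second summand of $\chi_*$ determines the sign of $c=\cL1$. Indeed, $D_N\hat\rho\to0$ as $N\to\infty$. Therefore, up to an error tending uniformly to zero, $c$ equals
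\[
\left\langle\ell_{\rho+D_0\chi^\delta}\left(\delta\,\partial_\delta D_0\chi^\delta\right)\right\rangle
=\left\langle\delta\,\partial_\delta\log\nu\left(\rho+D_0\chi^\delta\right)\right\rangle\leq-2\delta^2+C\delta^5.
\]
Thus $c\leq-\delta^2$, for $\delta$ small and $N$ large. The maximum principle gives $\sup|h|\leq\delta^{-2}\sup|\cL h|$.
Having index zero, $\cL:\mathcal{C}^{2,\frac12}(M)\to\mathcal{C}^{0,\frac12}(M)$ is then invertible.
On functions, our norms are the usual H\"older norms of the metrics $N^2g$, which have uniformly bounded geometry.
The Schauder estimates therefore hold with a constant independent of $N$, and
\begin{equation}\label{est1}
\|h\|_2\leq C\delta^{-2}\|\cL h\|_0.
\end{equation}

Finally, $\log\nu$ is smooth on $\cP(M)$. Hence, on a ball $\|h\|_2\leq C^{-1}$ the map $\mathcal{F}$ is well defined, and $Q(h)\coloneqq\mathcal{F}(h)-\mathcal{F}(0)-\cL h$ satisfies
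\begin{equation}\label{est2}
\|Q(h)-Q(h')\|_0\leq C\left(\|h\|_2+\|h'\|_2\right)\|h-h'\|_2.
\end{equation}
Use the same constant $C$ in \eqref{est0}, \eqref{est1} and \eqref{est2}.
The map $h\mapsto-\cL^{-1}(\mathcal{F}(0)+Q(h))$ sends $0$ to a function of norm at most $C^2\delta^3$, and its Lipschitz constant on the ball $\|h\|_2\leq2C^2\delta^3$ is at most $4C^4\delta$.
For $\delta$ small it is a contraction of this ball, and its fixed point solves $\mathcal{F}(h)=0$.
This is a second order equation with smooth data which is elliptic at $h\in\mathcal{C}^{2,\frac12}(M)$, so $h$ is smooth.
We conclude by taking $\chi\coloneqq N^{-2}(\langle\chi^\delta\rangle+h\chi_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmnorm}]
Let $K$ be given by Lemma \ref{lemapprox}. Choose $\delta$ so small that Proposition \ref{propexact} applies to $K$ and that $v\coloneqq e^{\delta^2}u<\nu(\rho_0)$.
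With $\varepsilon=\delta^5$, the lemma provides a form with values in $K$ satisfying \eqref{almost}.
The proposition corrects it to a positive form $\rho$ with $\nu(\rho)=u$. As $\rho-\rho_0$ lies in the image of $D$, the form $\rho$ is closed and cohomologous to $\rho_0$.
\end{proof}

\begin{corollary}\label{corwarp}
Let $M$ be a compact 6-manifold, and let $\f_0=\omega\W ds+\rho_0$ be a closed warped $\G_2$-structure on $M\times\Su$ with warping function $f_0$.
Then, every smooth function $f>f_0$ is the warping function of a closed warped $\G_2$-structure $\omega\W ds+\rho$ cohomologous to $\f_0$.
Moreover, $M$ has a symplectic half-flat $\SU(3)$-structure $(\omega,\psip)$, with $[\psip]$ a positive multiple of $[\rho_0]$.
\end{corollary}
\begin{proof}
By \eqref{dictionary}, the first assertion is Theorem \ref{thmnorm} for $u=f^{-3}$. For the second, take $u$ constant and $\psip=u^{-1/2}\rho$.
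\end{proof}

\section{Resolution of orbifolds}\label{ressect}
Let $Z$ be a compact 6-orbifold with a Type IIA structure $(\omega,\rho)$, and let $S$ be its singular set.
The isotropy groups preserve $\omega$ and $\rho$, so they are finite subgroups of $\SU(3)$.
Call a point {\em special} if its isotropy group fixes no non-zero vector. Special points are isolated, hence finite in number.
At any other singular point, the isotropy group is a subgroup $H\subset\SU(2)$ fixing exactly a complex line.
Thus, the complement $\Sigma\subset S$ of the special points is a smooth $J$-holomorphic curve, possibly disconnected.

Fine and Panov resolve their symplectic orbifolds by means of a K\"ahler model near the singular set \cite{FiPa1,FiPa2}.
We follow this idea, and we need to bring the 3-form into agreement with the model while keeping it closed and primitive.

\begin{lemma}\label{leminterp}
Let $B$ be the zero section of a Euclidean vector bundle, and let $(\omega,\rho)$ and $(\omega,\rho')$ be Type IIA structures on a neighbourhood of $B$.
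Assume that $\rho=\rho'$ at the points of $B$, and on the fibres over the complement of a compact set $B_0\subseteq B$.
Then, there is a 3-form $\chi$, supported over $B_0$ and arbitrarily close to it, such that $\rho+D\chi$ is positive and coincides with $\rho'$ near $B$.
\end{lemma}
\begin{proof}
Let $r$ be the norm on the fibres, and let $I$ be the homotopy operator of the radial retraction onto $B$.
If a closed form $\alpha$ is $O(r^m)$ with $m\geq1$, then $\alpha=dI\alpha$ and $I\alpha=O(r^{m+1})$.
Hence $\beta\coloneqq I(\rho'-\rho)=O(r^2)$. The form $\omega\W\beta$ is closed, since $\rho'-\rho$ is primitive.
Therefore, $\chi'\coloneqq I(\omega\W\beta)=O(r^3)$ satisfies $D\chi'=d\beta=\rho'-\rho$, and it vanishes over $B\smallsetminus B_0$.
Let $\chi\coloneqq\kappa(r/\varepsilon)\chi'$, where $\kappa$ is a cut-off function equal to $1$ near $0$.
As $D$ has order two, $D\chi=O(\varepsilon)$. Thus, $\rho+D\chi$ is positive for $\varepsilon$ small.
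\end{proof}

This construction commutes with the bundle isometries preserving the data, so it also applies to orbifold vector bundles.

\begin{proposition}\label{propint}
There is a 3-form $\chi$ on $Z$, supported arbitrarily close to $S$, such that $\rho+D\chi$ is positive and, on a neighbourhood of $S$,
it is the real part of a holomorphic volume form for an integrable complex structure.
\end{proposition}
\begin{proof}
Around each special point, choose an equivariant Darboux chart $\C^3/G$ in which $\rho$ takes the form \eqref{normalform} at the origin.
By Lemma \ref{leminterp}, with $B$ a point, we can assume that $\rho$ has constant coefficients in a smaller chart. The ends of $\Sigma$ lie in these flat charts.

Let $\mathcal{N}\to\Sigma$ be the normal bundle. Over each component of $\Sigma$, its fibre is $\C^2/H$, and its structure group is the quotient by $H$ of the normalizer of $H$ in ${\rm U}(2)$.
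Since $H\subset\SU(2)$, the determinant $\det\mathcal{N}$ is an ordinary line bundle.
The values of $\rho+i\hat\rho$ along $\Sigma$ define a nowhere vanishing section $\Psi_\Sigma$ of $K_\Sigma\otimes\det\mathcal{N}^*$.

Choose a connection on $\mathcal{N}$ which coincides over the ends with the flat one given by the charts.
As $\Sigma$ is a Riemann surface, it makes $\mathcal{N}$ a holomorphic orbifold bundle.
We have $\bar\partial\Psi_\Sigma=\alpha\otimes\Psi_\Sigma$, for a $(0,1)$-form $\alpha$ vanishing on the ends.
Adding to the connection a suitable imaginary 1-form times the identity, we can make $\alpha=0$.
Then, $\Psi_\Sigma$ defines a holomorphic volume form $\Psi'$ on the total space of $\mathcal{N}$, and
\[
\omega'\coloneqq{\rm pr}^*(\omega|_\Sigma)+\tfrac12\,\ddb\,r^2
\]
is a K\"ahler form near the zero section.

Identify neighbourhoods of $\Sigma$ in $\mathcal{N}$ and in $Z$ by the normal exponential map.
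The pairs $(\omega',\re\Psi')$ and $(\omega,\rho)$ agree at the points of $\Sigma$, and they agree identically over the ends.
Apply Moser's argument with the 1-form $I(\omega'-\omega)$, which is $O(r^2)$ and vanishes over the ends.
It gives a diffeomorphism near $\Sigma$ which carries $\omega'$ to $\omega$, is tangent to the identity along $\Sigma$, and is the identity over the ends.
We may thus assume $\omega'=\omega$. It remains to apply Lemma \ref{leminterp} with $B=\Sigma$ and $\rho'=\re\Psi'$.
\end{proof}

We now use the theorem of Bridgeland, King and Reid \cite{BKR}: for every finite group $G\subset\SL(3,\C)$,
the $G$-Hilbert scheme of $\C^3$ is irreducible and it is a crepant resolution of $\C^3/G$.
This means that it is smooth and that $dz^1\W dz^2\W dz^3$ extends to it as a holomorphic volume form.
These resolutions patch together, as one sees from their standard description as blow-ups (cf.~\cite{Yas}). We recall the argument.

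\begin{lemma}\label{lemblow}
Let $U$ be a three-dimensional complex orbifold whose isotropy groups lie in $\SL(3,\C)$ and have bounded order.
There is a coherent ideal sheaf $\cI$, vanishing exactly on the singular set, whose blow-up is a crepant resolution of $U$.
\end{lemma}
\begin{proof}
Let $q:V\to V/G$ be a chart. Given $|G|$ local sections $f_i$ of $q_*\cO_V$, consider the determinant $\det(f_i\circ g)_{i,\,g\in G}$.
The group acts on these determinants by a fixed sign character, so the products of two of them generate a coherent ideal $\cI_G$ on $V/G$.
It vanishes exactly at the non-free orbits.
The determinants are the Pl\"ucker coordinates of a free orbit, seen as a quotient of $q_*\cO_V$ of rank $|G|$.
Therefore, the blow-up of $\cI_G$, or of any of its powers, is the closure of the set of free orbits in the $G$-Hilbert scheme. It is a crepant resolution by \cite{BKR}.

Let $x\in V$ have stabilizer $H$. The stalk of $q_*\cO_V$ at $q(x)$ is $\bigoplus_{y\in Gx}\cO_{V,y}$, and by multilinearity we can take each $f_i$ in a single summand.
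The non-zero determinants then split into $[G:H]$ blocks, which shows that $\cI_G=\cI_H^{[G:H]}$ near $q(x)$.
If $m$ is a common multiple of the orders of the isotropy groups, the ideals $\cI_G^{m/|G|}$ thus agree on overlaps, and they define $\cI$.
\end{proof}

\begin{theorem}\label{thmres}
Let $Z$ be a compact 6-orbifold with a Type IIA structure $(\omega,\rho)$. There is a resolution $\pi:M\to Z$, locally modelled on crepant resolutions of $\C^3/G$,
with a Type IIA structure $(\widetilde\omega,\widetilde\rho)$ which agrees with $(\omega,\rho)$ outside any given neighbourhood of $S$.
If $\rho$ is exact, so is $\widetilde\rho$.
Consequently, $M$ has a symplectic half-flat $\SU(3)$-structure $(\widetilde\omega,\psip)$, where $\psip$ is exact whenever $\rho$ is.
\end{theorem}
\begin{proof}
By Proposition \ref{propint}, we can assume that $S$ has a neighbourhood $U$ on which $\omega$ is K\"ahler and $\Psi=\rho+i\hat\rho$ is holomorphic.
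Let $\pi:\widetilde U\to U$ be the blow-up of Lemma \ref{lemblow}, let $Y\coloneqq\pi^{-1}(S)$, and let $M$ be obtained from $Z$ by replacing $U$ with $\widetilde U$.
The form $\Psi$ extends to a holomorphic volume form on $\widetilde U$, so $\rho$ extends to a closed form $\widetilde\rho$ on $M$.
To obtain a Type IIA structure, it suffices to find a K\"ahler form on $\widetilde U$ which equals $\omega$ outside a compact set.

Cover $S$ by finitely many open sets $U_\alpha$ on which $\cI$ has generators $f_{\alpha i}$, and complete the cover of $U$ with $U_0=U\smallsetminus S$ and the generator $1$.
Take a subordinate partition of unity $\lambda_\alpha$, with $\lambda_0=1$ outside a compact set, whose members are smooth with respect to local embeddings of the complex space $U$ in some $\C^m$.
Let $\phi_\alpha\coloneqq\log\sum_i|f_{\alpha i}|^2$.
On $\widetilde U$, the differences $\phi_\alpha-\phi_\beta$ extend smoothly across $Y$, and $\ddb\phi_\alpha$ extends to the pull-back $\Theta_\alpha$ of a Fubini--Study form.
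Hence, $\ddb\sum\lambda_\alpha\phi_\alpha$ extends to a smooth, closed, compactly supported $(1,1)$-form $\Theta$.

Let $F$ be the composition of $\pi$ with a local embedding of $U$. On the vectors in $\ker dF$, the form $\Theta$ agrees with $\sum\lambda_\alpha\Theta_\alpha$.
It is positive there, because $(F,[f_{\alpha i}])$ is an embedding of the blow-up.
Thus, $\Theta+A\,\ddb|F|^2$ is locally positive for $A$ large.
Since the components of $F$ are holomorphic in the orbifold charts, $\ddb|F|^2\leq C\pi^*\omega$ locally on $\widetilde U$, away from $Y$.
By compactness, there are $\varepsilon>0$ and a Hermitian form $\gamma$ on $\widetilde U$ such that
\[
T\coloneqq\pi^*\omega+\varepsilon\,\Theta\geq\gamma\qquad\mbox{on }\widetilde U\smallsetminus Y.
\]
The local potentials of $T$ are continuous across $Y$, so this inequality holds on $\widetilde U$ in the sense of currents.
Patching them, we can write $T=\vartheta+\ddb w$, where $\vartheta$ is smooth, and $w$ is continuous on $\widetilde U$ and smooth outside $Y$.

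Let $\kappa\in\mathcal{C}^\infty_c(\widetilde U)$ be equal to $1$ near $Y$, and choose $t>0$ with $\frac12\gamma+2t\,\ddb\kappa>0$.
By Richberg's theorem \cite{Ric}, in the form of \cite[Lemma 2.15]{Dem}, there is a smooth function $w'$ with $|w'-w|<t/2$ and $\vartheta+\ddb w'\geq\frac12\gamma$.
The function $w''\coloneqq w'+t(2\kappa-1)$ satisfies $\vartheta+\ddb w''>0$. It is greater than $w+t/2$ near $Y$, and smaller than $w-t/2$ outside $\supp\kappa$.
A regularized maximum $\widetilde w$ of $w$ and $w''$ therefore equals $w''$ near $Y$ and $w$ outside $\supp\kappa$.
Then, $\widetilde\omega\coloneqq\vartheta+\ddb\widetilde w$ is the required K\"ahler form.

Suppose now that $\rho=d\beta$ on $Z$, a property which is not affected by Proposition \ref{propint}.
By Poincar\'e duality, we have to show that $\int_M\alpha\W\widetilde\rho=0$ for every closed 3-form $\alpha$ on $M$.
Using a partition of unity on the orbifold, it is enough to prove that $\int_{Z\smallsetminus S}\alpha\W d\beta'=0$ when $\beta'$ is supported in a chart $V/G$.
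This is clear if the chart does not meet $S$. Otherwise, we can take the chart inside $U$.
Let $\widetilde V$ be a resolution of the closure of the graph of the meromorphic map from $V$ to $\widetilde U$.
Both $\alpha$ and $\beta'$ pull back to smooth forms on $\widetilde V$, the second one with compact support.
The integral equals $|G|^{-1}\int_{\widetilde V}\alpha\W d\beta'$, which vanishes by Stokes' theorem.

The last assertion follows from Corollary \ref{corwarp}.
\end{proof}

\section{Examples}\label{exsect}
\subsection{Twistor spaces of hyperbolic orbifolds}
The twistor space $\cZ\cong\Hy^4\times{\mathbb S}^2$ of the hyperbolic 4-space carries Reznikov's symplectic form $\omega$ \cite{Rez}.
It is part of a symplectic half-flat $\SU(3)$-structure $(\omega,\psip)$ which is invariant under the orientation-preserving isometries of $\Hy^4$.
Moreover, $\psip$ is a constant multiple of the differential of the intrinsic torsion 2-form, so it has an invariant primitive (see \cite{Xu} and \cite[Sect.~6.2]{FiRa}).
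Thus, for every cocompact discrete group $\Gamma$ of such isometries, $\cZ/\Gamma$ is a compact symplectic half-flat orbifold with exact 3-form, and Theorem \ref{thmres} applies to it.

We choose the groups as in \cite{FiPa2}, relying on the following result.
\begin{theorem}[\cite{PaPe}]\label{thmPP}
Let $W$ be the group generated by the reflections in the facets of the compact right-angled 120-cell in $\Hy^4$, and let $W^+$ be its orientation-preserving subgroup.
For every finitely presented group $\Pi$, there is a subgroup $\Gamma\subseteq W^+$ of finite index such that the topological space $\Hy^4/\Gamma$ has fundamental group $\Pi$.
\end{theorem}

\begin{theorem}\label{thmgroups}\
\begin{enumerate}[{\rm i)}]
\item\label{gri} Every finitely presented group is the fundamental group of a compact 6-manifold admitting a symplectic half-flat $\SU(3)$-structure $(\omega,\psip)$ with $\psip$ exact.
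\item\label{grii} There are compact, simply connected, symplectic half-flat 6-manifolds with $b_3=0$ and arbitrarily large $b_2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Gamma\subseteq W^+$ have finite index, let $Z\coloneqq\cZ/\Gamma$, and let $\pi:M\to Z$ be given by Theorem \ref{thmres}.
Then, $M$ is symplectic half-flat with $\psip$ exact. Its topology is determined as in \cite{FiPa2}, and we include the details.

The finite subgroups of $W$ are conjugate into the stabilizers $\Z_2^4$ of the vertices.
Hence, the non-trivial isotropy groups of $Z$ are the diagonal subgroups $\Z_2$ and $\Z_2^2$ of $\SU(3)$.
The crepant resolutions of the corresponding quotients have one exceptional divisor over each singular axis, and no others.

The union of the fixed sets in $\cZ$ has codimension four, so $\pi_1(Z\smallsetminus S)=\Gamma$.
The group $\pi_1(M)$ is obtained by killing the meridians of the exceptional divisors, that is, the involutions of $\Gamma$ which fix a curve in $\cZ$.
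These are all the non-trivial elements with a fixed point in $\Hy^4$, since a rotation of a twistor fibre has a fixed point.
By Armstrong's theorem \cite{Arm}, the quotient of $\Gamma$ by the subgroup that they generate is $\pi_1(\Hy^4/\Gamma)$.
Together with Theorem \ref{thmPP}, this proves \ref{gri}).

To prove \ref{grii}), let $P$ be the right-angled polytope formed by a row of $m$ copies of the 120-cell, glued along opposite facets.
Let $\Gamma$ be the orientation-preserving subgroup of the reflection group of $P$. Then, $\Hy^4/\Gamma$ is the double of $P$, a 4-sphere, and $M$ is simply connected.
The fibres of $Z\to\Hy^4/\Gamma$ are oriented 2-spheres, so the Leray spectral sequence gives $H^3(Z,\R)=0$.

The singular set is a union of curves $C_i$ of two kinds. Over each vertex of $P$, the whole fibre ${\mathbb S}^2/\Z_2^2$ is singular.
Over each interior point of a 2-face there are two singular points $\pm J$. They come together over the boundary of the face, so they sweep out its double.
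In both cases, $C_i$ is a 2-sphere.

The fibre of $\pi$ is a rational curve over the points with isotropy $\Z_2$.
At a point with isotropy $\Z_2^2$, three of the $C_i$ meet, and the resolution is the toric variety given by a subdivision of a triangle using the midpoints of its edges.
It retracts onto the fibre, its cohomology vanishes in degrees other than $0$ and $2$, and the three exceptional divisors give a basis in degree $2$.
Therefore, $R^2\pi_*\R=\bigoplus_i\R_{C_i}$, and the other higher direct images vanish.
Since $H^1(C_i,\R)=0$ and $H^3(Z,\R)=0$, the Leray spectral sequence of $\pi$ shows that $b_3(M)=0$ and that $b_2(M)$ is at least the number of the curves $C_i$.
This number exceeds that of the vertices of $P$, which tends to infinity with $m$.
\end{proof}

\subsection{Closed G$_{\mathbf2}$-structures on Riemannian products}
\begin{corollary}
For every finitely presented group $\Pi$, there is a compact 7-manifold $M\times\Su$ with fundamental group $\Pi\times\Z$ carrying a closed $\G_2$-structure $\omega\W ds+\psip$ whose metric is a Riemannian product.
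For $\Pi$ trivial, there are infinitely many homotopy types of such manifolds which admit no torsion-free $\G_2$-structure.
\end{corollary}
\begin{proof}
The first assertion follows from point \ref{gri}) of Theorem \ref{thmgroups}. Let $M$ be as in point \ref{grii}), and suppose that $M\times\Su$ has a torsion-free $\G_2$-structure.
By the Cheeger--Gromoll splitting theorem, its universal cover is a Riemannian product $M'\times\R$, where $M'$ is compact with holonomy contained in $\SU(3)$.
The parallel 3-forms give $b_3(M')\geq2$. This is impossible, as $M'$ is homotopy equivalent to $M$.
\end{proof}

\begin{remark}
On the latter manifolds, the Laplacian flow cannot converge to a torsion-free structure. We do not determine whether it exists for all positive times.
In particular, we do not claim that our structures satisfy the conditions on the intrinsic torsion under which immortal solutions were found in \cite{FiRa}.
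We also leave open whether every compact symplectic 6-manifold with $c_1=0$ is symplectic half-flat.
By Corollary \ref{corwarp}, this is now equivalent to the existence of a closed section of the open subbundle $\cP(M)$ of the primitive 3-forms.
\end{remark}

\end{document}
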